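\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\tr}{tr}
\newcommand{\D}{\mathbb D}
\newcommand{\Hs}{\mathbb H^3}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\mathcal G}

\begin{document}

\title[The image of the Bers embedding]{A geometric criterion for the Bers embedding to fill the interior of the space of univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bers embedding realizes the Teichm\"uller space of a Fuchsian group $\Gamma$ as a domain $T(\Gamma)$ in the set $S(\Gamma)$ of invariant Schwarzian derivatives of univalent functions. By theorems of Gehring and Shiga, $T(\Gamma)$ is the whole interior of $S(\Gamma)$ if $\Gamma$ is trivial or cofinite. We decide this question for every Riemann surface whose injectivity radius is bounded above. Equality holds exactly when, for every $\eta>0$, the closed geodesics shorter than $\eta$ cut the surface into pieces of uniformly bounded area. Otherwise the interior has continuum many components, which remain disjoint in the target of the quotient Bers embedding. As an application, among the regular covers of a surface of finite area, equality holds only for the finite covers and the universal cover.
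\end{abstract}

\maketitle

\section{Introduction}\label{1}

The Bers embedding maps the Teichm\"uller space of a Fuchsian group $\Gamma$ onto a bounded domain $T(\Gamma)$ in the Banach space $B(\Gamma)$ of hyperbolically bounded holomorphic quadratic automorphic forms. This domain lies in the closed set $S(\Gamma)$ of those forms which are Schwarzian derivatives of univalent functions. The relation between the two sets has been studied since Bers \cite{Be}. The basic question on the interior is whether
\begin{equation}\label{star}
\Int S(\Gamma)=T(\Gamma).
\end{equation}
Gehring \cite{Ge} proved this for the trivial group, and Zhuravlev \cite{Zh} showed that $T(\Gamma)$ is always a component of the interior. Shiga \cite{Sh} proved \eqref{star} for cofinite groups, and Sugawa \cite{Su} for compact bordered surfaces. See Matsuzaki \cite{Mat2} for the analogous question on discrete holonomy. For infinitely generated groups, Matsuzaki \cite{Mat1} found points of $S(\Gamma)$ outside the closure of $T(\Gamma)$, and Matsuda \cite{Md} studied the Bers boundary. These results do not decide \eqref{star}.

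The same question arises for the quotient Bers embedding, which takes values in $B(\Gamma)$ modulo the subspace $B_0(\Gamma)$ of forms vanishing at infinity. Earle, Markovic and Saric \cite{EMS} proved that this map is injective. Matsuzaki \cite{Mat3} extended the injectivity to several smaller subspaces by identifying the intersections of $T(\Gamma)$ with their affine translates. It is then natural to ask whether the image of the quotient map can be recognized from univalence alone.

In this paper, we answer both questions for all Riemann surfaces $R=\D/\Gamma$ whose injectivity radius is bounded above. \emph{Equality \eqref{star} holds if and only if, for every $\eta>0$, the closed geodesics shorter than $\eta$ cut $R$ into pieces of uniformly bounded area.} The bound may depend on $\eta$ in any way. When the condition fails, $\Int S(\Gamma)$ has continuum many components with pairwise disjoint images in $B_0(\Gamma)\backslash B(\Gamma)$. In particular, this happens for \emph{every} noncompact surface whose injectivity radius is bounded above and below. The precise statement is Theorem \ref{criterion}.

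Both directions rest on a linear principle, given in Section \ref{3}, which compares the interior property with the extension of vector fields. In Section \ref{4}, we prove that the condition is sufficient. We apply Sullivan's stability theorem to each piece. We then control how the pieces are joined by Thurston's bending, following Gehring's idea of perturbing a univalent function until two values collide.

Necessity is proved in Sections \ref{5} and \ref{6}, with no upper bound on the injectivity radius. We construct quasi-Fuchsian groups containing elements $b_0,b_1,\dots$ of bounded displacement, such that the short loops on the fixed surface represent $y_0=b_0$ and $y_{k+1}=b_kb_{k+1}b_k^{-1}$. As a word in these loops, $b_k$ has exponential length, so the groups degenerate. However, in a certain Schottky group the linearization of the recursion $b_{k+1}=b_k^{-1}y_{k+1}b_k$ is nilpotent. Perturbations therefore do not accumulate, and the groups stay away from the boundary of $T(\Gamma)$. The recursion has the same form as the iteration in J{\o}rgensen's inequality \cite{Jo}.

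In Section \ref{7}, we state the criterion and apply it to regular covers and flute surfaces. For surfaces with unbounded injectivity radius we obtain a necessary condition for \eqref{star}, but not a characterization.

\section{Preliminaries and known results}\label{2}

Throughout, $\Gamma$ is a torsion-free Fuchsian group acting on the unit disk $\D$ and on $\D^*=\Chat-\overline{\D}$. The reflection $z^*=1/\bar z$ identifies $R=\D/\Gamma$ isometrically with $\D^*/\Gamma$. Hyperbolic metrics have curvature $-1$. The density on a domain $D$ is $\rho_D$, and $d$ denotes hyperbolic distance.

The space $B(\Gamma)$ consists of the $\Gamma$-invariant holomorphic quadratic forms on $\D^*$ with $\|\varphi\|=\sup\rho_{\D^*}^{-2}|\varphi|<\infty$. Its subspace $B_0(\Gamma)$ consists of those for which $\rho_{\D^*}^{-2}|\varphi|$ vanishes at infinity on $R$. For $\varphi\in S(\Gamma)$, let $f_\varphi$ be a univalent map of $\D^*$ with Schwarzian derivative $\varphi$, and set $\Omega^*=f_\varphi(\D^*)$. This map conjugates each $\gamma\in\Gamma$ to a M\"obius transformation $\widehat\gamma$. The correspondence $\gamma\mapsto\widehat\gamma$ is an isomorphism onto a Kleinian group $G$, and sends parabolic elements to parabolic elements.

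We recall some standard facts (see \cite{Leh}, \cite{DE}). The set $S(\Gamma)$ is closed under locally uniform convergence, and $\|\varphi\|\le 3/2$ on it. A point $\varphi\in S(\Gamma)$ belongs to $T(\Gamma)$ if and only if $\Omega^*$ is a quasidisk. For an invariant Beltrami coefficient $\mu$ on $\D$, let $f_\mu$ be a quasiconformal map of $\Chat$ with dilatation $\mu$ on $\D$ and $0$ on $\D^*$. The Bers projection $\mu\mapsto S_{f_\mu|\D^*}$ is a holomorphic submersion onto $T(\Gamma)$.

We use the following three theorems.

\begin{theorem}[\cite{Ge}, \cite{Sh}]\label{GS}
If $\Gamma$ is trivial or $R$ has finite area, then \eqref{star} holds.
\end{theorem}

\begin{theorem}[\cite{EKK}]\label{EKK}
Let a holomorphic motion of a $G$-invariant set, parametrized by a disk, conjugate $G$ to groups of M\"obius transformations. Then it extends to a holomorphic motion of $\Chat$ with the same property.
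\end{theorem}

\begin{theorem}[\cite{Sul}; see also {\cite[Chapter 7]{MT}}]\label{Sul}
Let $G$ be a finitely generated, torsion-free, non-elementary Kleinian group. Suppose that every representation close to the inclusion which keeps parabolic elements parabolic is induced by a quasiconformal conjugation. Then $G$ is geometrically finite.
\end{theorem}

We use the upper half-space model of $\Hs$ and put $o=(0,1)$. Let $D\subset\Chat$ be a simply connected hyperbolic domain and let $w\in D$. Take a Riemann map $\D\to D$ sending $0$ to $w$, and let $M$ be the M\"obius transformation with the same $2$-jet at $0$. The \emph{Epstein map} \cite{Ep} is defined by $e_D(w)=M(o)$. The theorems of Koebe and Nehari give the first two of the following properties.
\begin{itemize}
\item[(E1)] The map $e_D$ commutes with M\"obius transformations, depends continuously on the Riemann map, and is Lipschitz with an absolute constant. The visual metric from $e_D(w)$ agrees with $\rho_D$ at $w$. The hyperbolic disk of radius $1/2$ about $w$ contains a visual disk about $w$ whose radius is an absolute constant.
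\item[(E2)] If the hyperbolic disk of radius $r$ about $w$ omits $\infty$, then $e_D(w)$ is within a distance $C(r)$ of $(w,1/\rho_D(w))$.
\item[(E3)] $D$ is a quasidisk if and only if $e_D$ is a quasi-isometric embedding.
\end{itemize}
For (E3), a quasiconformal map of $\Chat$ extends to a quasi-isometry of $\Hs$ which commutes with Epstein maps up to a bounded error. Conversely, if $e_D$ is a quasi-isometric embedding, it extends to a quasi-M\"obius parametrization of $\partial D$. We write $e_\varphi=e_{\Omega^*}\circ f_\varphi$.

\begin{lemma}\label{two}
Suppose that $g_1,g_2$ freely generate a Kleinian group and that both move each of the points $p,q\in\Hs$ by at most $L$. Then $d(p,q)\le C(L)$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence with $p=o$ and $d(p,q)\to\infty$. A subsequence of the pairs converges, and the limit pair freely generates a discrete group \cite{Jo}. By convexity of the displacement, both limit elements have bounded displacement along a common ray. They fix its endpoint, which is impossible.
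\end{proof}

Let $\g$ be the Lie algebra of holomorphic vector fields on $\Chat$. For $p\in\Hs$, let $|X|_p$ be the maximal length of $X\in\g$ in the visual metric from $p$. Then $|X|_p\le e^{d(p,q)}|X|_q$.

A continuous vector field $W$ on $\Chat$ is \emph{quasiconformal} if $\bar\partial W\in L^\infty$. Every bounded Beltrami differential is of this form. The Cauchy integral gives two standard estimates with an absolute constant $C$. First, for every $p$ there is $X\in\g$ such that
\begin{equation}\label{V1}
W-X \text{ has visual length at most } C\|\bar\partial W\|_\infty \text{ from } p.
\end{equation}
Second, if $W$ vanishes at $0,1,\infty$ and $|w-1|\le1/2$, then
\begin{equation}\label{V2}
|W(w)|\le C\|\bar\partial W\|_\infty\,|w-1|\log(1/|w-1|).
\end{equation}

\section{A general principle}\label{3}

Let $D$ be a simply connected invariant domain of a Kleinian group $G$. A cocycle $\chi:G\to\g$ defines an affine action $g\cdot X=g_*X+\chi(g)$. A \emph{section} on $D$ is a smooth map $k:D\to\g$ satisfying $k(gw)=g\cdot k(w)$ for some cocycle. Equivalently, $dk$ is an invariant closed $\g$-valued $1$-form. We denote by $\|dk\|$ the supremum of $|dk(\xi)|_{e_D(w)}$ over all $w\in D$ and all hyperbolic unit vectors $\xi$ at $w$.

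A section defines the vector field $V_k(w)=k(w)(w)$ on $D$. We have $V_k-g_*V_k=\chi(g)$. Hence $\bar\partial V_k$ is $G$-invariant, and $\|\bar\partial V_k\|_\infty\le\|dk\|$ by (E1).

For $0<\varepsilon\le1$, we call $(\Gamma,\varphi)$ \emph{$\varepsilon$-stable} if $S(\Gamma)$ contains the open ball of radius $\varepsilon$ about $\varphi$.

\begin{proposition}\label{extend}
Suppose that $(\Gamma,\varphi)$ is $\varepsilon$-stable, and let $k$ be a section on $\Omega^*$ with $\|dk\|<\infty$. Then $V_k$ extends to a quasiconformal vector field $V$ on $\Chat$ such that $\bar\partial V$ is $G$-invariant and $\|\bar\partial V\|_\infty\le C\|dk\|/\varepsilon$, where $C$ is absolute.
\end{proposition}

\begin{proof}
Take a quasiconformal field $W$ with $\bar\partial W=\bar\partial V_k$ on $\Omega^*$ and $\bar\partial W=0$ elsewhere. Then $U=V_k-W$ is holomorphic on $\Omega^*$, and $\psi=U'''$ is a $G$-invariant quadratic form. On the hyperbolic unit disk about $w$, the field $V_k-k(w)$ has visual length at most $C\|dk\|$ from $e_{\Omega^*}(w)$. By \eqref{V1} and Cauchy's estimate, $\|\psi\|\le C\|dk\|$.

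For $|t|<\varepsilon/\|\psi\|$, the normalized maps $f_{\varphi+tf_\varphi^*\psi}\circ f_\varphi^{-1}$ form an equivariant holomorphic motion of $\Omega^*$. Its initial velocity is $U$ modulo $\g$. By Theorem \ref{EKK} and the Schwarz lemma, $U$ extends to a quasiconformal field whose $\bar\partial$-derivative is invariant and has norm at most $\|\psi\|/\varepsilon$. We add $W$ to this extension.
\end{proof}

The next proposition works in the opposite direction.

\begin{proposition}\label{radius}
Let $\varphi\in T(\Gamma)$ and $\Omega=\Chat-\overline{\Omega^*}$. Suppose that there are an equivariant Borel map $w\mapsto w^\dagger$ from $\Omega$ to $\Omega^*$ and a constant $K$ with the following properties:
\begin{enumerate}
\item $d(e_\Omega(w),e_{\Omega^*}(w^\dagger))\le K$ for every $w\in\Omega$;
\item $|j(w_1^\dagger)-j(w_2^\dagger)|_{e_\Omega(w_1)}\le K\|dj\|$ for every section $j$ on $\Omega^*$ and all $w_1,w_2$ with $d_\Omega(w_1,w_2)\le1$.
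\end{enumerate}
Then $T(\Gamma)$ contains a ball about $\varphi$ whose radius depends only on $K$.
\end{proposition}

\begin{proof}
Let $\nu$ be a bounded $G$-invariant Beltrami differential supported on $\Omega$. For $\|\nu\|_\infty<1$, let $\Psi(\nu)\in T(\Gamma)$ be the Schwarzian derivative of $f_\varphi$ followed by a quasiconformal map with dilatation $\nu$. If $\bar\partial W=\nu$ and $\psi=W'''|_{\Omega^*}$, then $d\Psi_0(\nu)=f_\varphi^*\psi$. The map $d\Psi_0$ is onto. We will replace $\nu$ by a differential $\nu'$ with the same image and with $\|\nu'\|_\infty\le CK\|\psi\|$.

Let $j(w)\in\g$ be the $2$-jet of $W$ at $w\in\Omega^*$. This is a section for the cocycle $W-g_*W$. Since $dj=\frac12\psi(w)(\zeta-w)^2\partial_\zeta\,dw$, we have $\|dj\|\le C\|\psi\|$. Average $w\mapsto j(w^\dagger)$ against a fixed smooth radial probability kernel on $\Omega$, supported in hyperbolic radius $1/2$. The result is a section $k$ on $\Omega$ for the same cocycle. By (2), $\|dk\|\le CK\|\psi\|$, and $|k(w)-j(w^\dagger)|_{e_\Omega(w)}$ is bounded. Set $\nu'=\bar\partial V_k$.

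By \eqref{V1} and Cauchy's estimate, $W-j(w^\dagger)$ has uniformly bounded visual length from $e_{\Omega^*}(w^\dagger)$. Hence, by (1), $W-V_k$ has bounded hyperbolic length on $\Omega$. Its spherical length is thus bounded by a multiple of the distance to $\partial\Omega$. A cutoff near $\partial\Omega$ shows that its extension $Z$ by zero satisfies $\bar\partial Z=\nu-\nu'$ on $\Chat$. Then $W-Z$ is a potential of $\nu'$ which equals $W$ on $\Omega^*$. Therefore $d\Psi_0(\nu')=d\Psi_0(\nu)$.

Since $\|\Psi\|\le3/2$, Cauchy's estimate gives $\|d\Psi_\nu-d\Psi_0\|\le C\|\nu\|_\infty$ for $\|\nu\|_\infty\le1/2$. Successive approximation now shows that the image of $\Psi$ contains the required ball.
\end{proof}

\section{Surfaces with bounded thick parts}\label{4}

For $0<\eta\le1$, the primitive closed geodesics on $R$ shorter than $\eta$ are simple and mutually disjoint. We call the components of their complement the \emph{$\eta$-pieces} of $R$. The lifts of these geodesics to $\D^*$ are called \emph{walls}. The closures of the components of the complement of the walls are called \emph{chambers}.

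The goal of this section is the following theorem.

\begin{theorem}\label{positive}
Suppose that the injectivity radius of $R$ is bounded above and that, for every $\eta$, the $\eta$-pieces have uniformly bounded area. Then $\Int S(\Gamma)=T(\Gamma)$.
\end{theorem}

We first show that stability passes to limits. Fix a base point $z_0\in\D^*$.

\begin{lemma}\label{limit}
Let $(\Gamma_n,\varphi_n)$ be $\varepsilon$-stable, and suppose that $\varphi_n\to\varphi_\infty$ locally uniformly.
\begin{enumerate}
\item If $\Gamma_n$ converges geometrically to a discrete group $\Gamma_\infty$, then $(\Gamma_\infty,\varphi_\infty)$ is $\varepsilon/3$-stable.
\item If the injectivity radius for $\Gamma_n$ at $z_0$ tends to $0$, then $\varphi_\infty\in T(1)$.
\item If $z_0$ lies on the axes of elements $\gamma_n\in\Gamma_n$ whose translation lengths tend to $0$, then $\widehat\gamma_n$ is loxodromic for large $n$, and its axis stays at a bounded distance from $e_{\varphi_n}(z_0)$.
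\end{enumerate}
\end{lemma}

\begin{proof}
The Bergman projection from bounded measurable quadratic forms to bounded holomorphic ones has norm at most $3$. It commutes with the M\"obius group and has an integrable kernel. Suppose that a holomorphic form $\psi$ with $\|\psi\|<\varepsilon/3$ is the a.e.\ limit of $\Gamma_n$-invariant measurable forms $\psi_n$ with $\|\psi_n\|\le\|\psi\|$. Projecting $\psi_n$ and using dominated convergence, we see that $\varphi_\infty+\psi\in S(1)$.

For (1), take $\psi\in B(\Gamma_\infty)$. Let $\psi_n$ be the invariant form which equals $\psi$ on the Dirichlet domain of $\Gamma_n$ centered at $z_0$. Then $\psi_n\to\psi$ a.e.

In (2), $\varphi_\infty$ is invariant under a parabolic or hyperbolic one-parameter group. We use the upper half-plane. In the parabolic case, $\varphi_\infty$ is a bounded constant multiple of $dz^2$, so it is $0$. In the hyperbolic case, we may assume that $\Gamma_n$ contains $z\mapsto e^{\ell_n}z$ with $\ell_n\to0$, and that
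$$
\varphi_\infty=\tfrac12(1-\alpha^2)\,dz^2/z^2 .
$$
This is the Schwarzian derivative of $z^\alpha$, or of $\log z$ if $\alpha=0$. Up to the sign of $\alpha$, this map is univalent exactly when $|\alpha-1|\le1$, and its image is a quasidisk when $|\alpha-1|<1$.

Define $\psi_n$ to be $t\,dz^2/z^2$ on the standard collar of the imaginary axis, extended by invariance and by zero. These collars exhaust the half-plane. Hence $\varphi_\infty+t\,dz^2/z^2\in S(1)$ for all small complex $t$, which forces $|\alpha-1|<1$.

Finally, normalize so that $f_{\varphi_n}\to z^\alpha$. Suitable powers of $\widehat\gamma_n$ converge to the loxodromic map $w\mapsto e^\alpha w$. This proves (3).
\end{proof}

\begin{lemma}\label{finite}
Suppose that the injectivity radius of $R$ is bounded above and that $\varphi\in\Int S(\Gamma)$. Let $P\subset R$ be a connected subsurface of finite area, closed in $R$ and bounded by closed geodesics. If a complete geodesic of $\D^*$ projects into $P$, then its image under $e_\varphi$ is not contained in a horoball.
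\end{lemma}

\begin{proof}
If $P=R$, this follows from Theorem \ref{GS} and (E3). Otherwise $\Gamma_P=\pi_1(P)$ has a finite free basis containing generators of all the cusps of $P$. The representations of $\Gamma_P$ which send these generators to parabolic elements form a connected complex manifold $\mathcal R$.

A tangent vector to $\mathcal R$ at $\gamma\mapsto\widehat\gamma$ is a cocycle which is a coboundary on each cusp group. Its class is represented by a closed $1$-form with compact support in $P$, with values in the flat bundle $E$ with fiber $\g$. Since $R$ has no funnels, each component of $R-P$ has non-elementary fundamental group. Thus
$$
H^2_c(R-P;E)\cong H_0(R-P;E)=0,
$$
and $H^1_c(R;E)\to H^1_c(P;E)$ is onto. So our cocycle is the restriction of the cocycle of a section $k$ with $\|dk\|<\infty$. By Proposition \ref{extend}, it is tangent to a quasiconformal deformation.

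By the implicit function theorem, all nearby points of $\mathcal R$ are quasiconformal deformations of the image $G_P$ of $\Gamma_P$. If $\widehat\gamma$ is parabolic, it follows that $\tr^2\gamma=4$ on all of $\mathcal R$, so $\gamma$ is parabolic. By Theorem \ref{Sul}, $G_P$ is geometrically finite.

A type-preserving isomorphism of geometrically finite groups induces a homeomorphism $\xi$ between their limit sets, which extends the orbit map continuously \cite{Fl}, \cite{Tu}. Let $a$ be an endpoint of the given geodesic. If $a$ is not parabolic, the geodesic returns infinitely often to a compact part of $P$, so its image accumulates at $\xi(a)$. If $a$ is fixed by a parabolic $\gamma\in\Gamma_P$, the displacement of $\widehat\gamma$ along the image tends to $0$, and the same conclusion holds. The image thus accumulates at two distinct points of $\Chat$.
\end{proof}

In the rest of this section, $R$ is as in Theorem \ref{positive}, $(\Gamma,\varphi)$ is $\varepsilon$-stable, and $e=e_\varphi$. The next proof adapts the familiar bounded-orbit test for uniform hyperbolicity.

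\begin{lemma}\label{chamber}
For every $\eta$ there is $K$ such that $d(a,b)\le K\,d(e(a),e(b))+K$ whenever $a$ and $b$ lie in one chamber.
\end{lemma}

\begin{proof}
By (E1), a ball of radius $h$ in $\Hs$ contains the images of at most $C(h)$ points with mutual distances at least $1$. It is therefore enough to show that $e([a,b])$ stays at a uniformly bounded distance from the geodesic segment $[e(a),e(b)]$.

Suppose that the maximal distance tends to infinity along a sequence of pairs. Move a point attaining it to $z_0$, and its image to $o$. In the limit we obtain a form $\varphi_\infty$ and a complete geodesic through $z_0$. The distance functions from the segments, normalized to vanish at $o$, converge to a Busemann function. Hence $e_{\varphi_\infty}$ maps this geodesic into a horoball.

By Lemma \ref{limit} (2) and (E3), the injectivity radii at $z_0$ are bounded below. So a subsequence of the groups converges to a discrete group $\Gamma_\infty$, and $\varphi_\infty\in\Int S(\Gamma_\infty)$. The injectivity radius of the limit surface is bounded above. Its closed geodesics of length at most $\eta/2$ are limits of geodesics shorter than $\eta$, so our complete geodesic crosses none of them. Each compact connected set in their complement is a limit of subsets of single $(\eta/2)$-pieces of $R$. Thus the complementary components have finite area. This contradicts Lemma \ref{finite}.
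\end{proof}

The constant $K$ may be very large when $\eta$ is small. In contrast, the constants $C_0,C_1,\dots$ below depend only on $\varepsilon$.

Let $\eta$ be small in terms of $\varepsilon$. By Lemma \ref{limit} (3), the stabilizer of each wall $c$ has loxodromic image, and $e(c)$ is within Hausdorff distance $C_0$ of its axis $\mathcal A_c$. A generator moves the points of $e(c)$ by $O(\eta)$. By the Margulis lemma, the axes of distinct walls are therefore at distance at least $D(\eta)$, where $D(\eta)\to\infty$ as $\eta\to0$.

\begin{lemma}\label{bend}
Let $a$ and $b$ lie in the two chambers adjacent to a wall $c$, one in each. Then $[e(a),e(b)]$ meets the $C_1$-neighborhood of $\mathcal A_c$.
\end{lemma}

\begin{proof}
Normalize so that $\mathcal A_c$ has endpoints $0,\infty$, and let $Y=w\partial_w$. Take a fixed smooth function $h$ of the signed distance from $c$, which passes from $0$ to $1$ within the $1$-neighborhood of $c$. The translates of $Y\,dh$ under the cosets of the stabilizer of $c$ have disjoint supports. Their sum is $dk$ for a section $k$, and $\|dk\|$ is bounded in terms of $C_0$. Outside the $1$-neighborhoods of the walls, we can arrange that $k=0$ on the chamber of $a$ and $k=Y$ on the chamber of $b$.

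Let $V$ be the extension given by Proposition \ref{extend}. By continuity, it vanishes at $0$ and $\infty$. Let $a'$ and $b'$ lie in these two parts of the chambers. Then $V$ vanishes at $f_\varphi(a')$ and equals $Y$ at $f_\varphi(b')$. After scaling, \eqref{V2} gives
$$
|f_\varphi(b')/f_\varphi(a')-1|\ge\kappa,
$$
where $\kappa>0$ depends only on $\varepsilon$.

Moving $a$ and $b$ a bounded distance, we may assume that the unit disks about them lie in these parts. Write $e(a)=(w_a,t_a)$ and $e(b)=(w_b,t_b)$. We may assume that both points are far from $\mathcal A_c$, that is, $t_a/|w_a|$ and $t_b/|w_b|$ are small in terms of $\kappa$. By (E1), we can choose $a'$ and $b'$ in the unit disks with $|f_\varphi(a')-w_a|\le Ct_a$ and $|f_\varphi(b')-w_b|\le Ct_b$. Hence $|w_b/w_a-1|\ge\kappa/2$. The segment $[e(a),e(b)]$ passes near $(w_a,|w_a-w_b|)$, and this point is at a bounded distance from $\mathcal A_c$.
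\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Let $c_1,\dots,c_N$ be the walls separating $a$ from $b$, in order. By Lemma \ref{chamber}, we may assume that $N\ge1$. Put $q_0=e(a)$ and $q_{N+1}=e(b)$. For $1\le i<N$, let $q_i$ be the point of $\mathcal A_{c_i}$ nearest to $\mathcal A_{c_{i+1}}$. Let $q_N$ be the point of $\mathcal A_{c_N}$ nearest to $e(b)$. For $1\le i\le N$, choose $z_i\in c_i$ with $d(e(z_i),q_i)\le C_0$.

By Lemma \ref{bend}, $[q_{i-1},q_{i+1}]$ passes near $\mathcal A_{c_i}$. The projection of $q_{i+1}$ to this axis is within distance $1$ of $q_i$, so the segment passes near $q_i$. Thus the Gromov products satisfy $(q_{i-1}|q_{i+1})_{q_i}\le C_2$. We also have $d(q_i,q_{i+1})\ge D(\eta)$ for $1\le i<N$.

Fix $\eta$ so that $D(\eta)$ is large compared with $C_2$. By hyperbolicity and induction, $(q_0|q_{i+1})_{q_i}\le C_3$ for all $i$. Therefore
$$
d(q_0,q_{N+1})\ge\sum_{i=0}^N d(q_i,q_{i+1})-2C_3N\ge\frac12\sum_{i=0}^N d(q_i,q_{i+1})-2C_3 ,
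$$
provided that $D(\eta)\ge\max\{4C_3,1\}$. Consecutive points of $a,z_1,\dots,z_N,b$ lie in a common chamber, and $N-1$ is at most the last sum. By Lemma \ref{chamber}, $d(a,b)\le K'd(e(a),e(b))+K'$ with $K'$ independent of $a$ and $b$. By (E3), $\varphi\in T(\Gamma)$.
\end{proof}

\section{Surgery along a chain of handles}\label{5}

Let $R_L$ be the set of points of $R$ at which there are two non-commuting loops of length at most $L$. In this section and the next, we assume that for some $L$ the diameters of the components of $R_L$ are not bounded. We will transplant a Schottky group into $R$.

We begin with the model. Let $H=\langle a,\tau\rangle$ be the Fuchsian group of a pair of pants whose boundary geodesics are represented by $a$, $\tau$, $a\tau$ and have lengths $1$, $1$, $2$. This is a Schottky group, and its limit set has zero length. Put $b=a\tau^{-1}$ and $b_k=\tau^kb\tau^{-k}$.

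\begin{lemma}\label{nil}
The operators $P_k=1-(b_k^{-1})_*$ on $\g$ satisfy $P_{k+2}P_{k+1}P_k=0$.
\end{lemma}

\begin{proof}
Set $T=\tau_*^{-1}P_0=\tau_*^{-1}-a_*^{-1}$. Then $P_2P_1P_0=\tau_*^3T^3$. Since $b_*$ has a fixed vector, $\det T=0$. A hyperbolic element $g$ of translation length $\ell$ has $\tr g_*=1+2\cosh\ell$. Hence $\tr T=0$ and
$$
\tr T^2=\tr\tau_*^{-2}+\tr a_*^{-2}-2\tr(a\tau)_*^{-1}=0 .
$$
As $\dim\g=3$, we get $T^3=0$.
\end{proof}

Every free basis of a Schottky group is a system of Schottky generators \cite{Ch}. So $H$ has a fundamental domain $Q$ bounded by four smooth Jordan curves $\mathsf A^\pm$, $\mathsf B^\pm$ with $\tau(\mathsf A^-)=\mathsf A^+$ and $b(\mathsf B^-)=\mathsf B^+$. In $Q$ we draw three disjoint trees:
\begin{itemize}
\item a tripod $\mathsf T_1$ with center $u$ and ends on $\mathsf A^-$, $\mathsf A^+$, $\mathsf B^+$;
\item a tripod $\mathsf T_2$ with center $v$ and ends on $\mathsf A^-$, $\mathsf B^+$, $\mathsf B^-$;
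\item an arc $\mathsf T_3$ from $\mathsf B^-$ to $\mathsf A^+$.
\end{itemize}
This is possible because collapsing the four holes gives a theta graph, which is planar. Each curve carries two ends, so we can prescribe how they match. We require that $\tau$ take the ends of $\mathsf T_1,\mathsf T_2$ on $\mathsf A^-$ to those of $\mathsf T_1,\mathsf T_3$ on $\mathsf A^+$, respectively. We require that $b$ take the ends of $\mathsf T_2,\mathsf T_3$ on $\mathsf B^-$ to those of $\mathsf T_2,\mathsf T_1$ on $\mathsf B^+$, respectively.

The $H$-orbit of the trees is a graph $\G$ in the domain of discontinuity $\Omega(H)$, and we take its edges to be smooth. They are the translates of three arcs, which join $u$ to $\tau u$, $u$ to $b\tau v$, and $v$ to $bv$. We conjugate $H$ so that $\infty$ is an interior point of $Q$ outside $\G$.

The group $H_n=\langle b_0,\dots,b_n\rangle$ is a Schottky group. Its fundamental domain consists of $Q,\tau Q,\dots,\tau^nQ$ and two disks capping the ends. We give $S_n=\Omega(H_n)/H_n$ a conformal metric which comes from a fixed $H$-invariant metric on $\Omega(H)$, extended over the caps in a fixed way.

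Let $u_k,v_k\in S_n$ be the images of $\tau^ku,\tau^kv$ for $0\le k\le n$. The graph $\G_n\subset S_n$ consists of the edges $u_ku_{k+1}$ and $u_kv_{k+1}$ for $k<n$, the loop at each $v_k$, and one further edge $u_0v_0$. This last edge is formed by joining the ends of $\mathsf T_1$ and $\mathsf T_2$ through the cap bounded by $\mathsf A^-$. Based at $u_0$, the loops of $\G_n$ represent
\begin{equation}\label{words}
y_0=b_0,\qquad y_{k+1}=b_kb_{k+1}b_k^{-1}\quad(0\le k<n).
\end{equation}
These elements form a free basis of $H_n$. Thus $\pi_1(\G_n)\to H_n$ is an isomorphism, and the preimage of $\G_n$ in $\Omega(H_n)$ is a tree.

\begin{lemma}\label{product}
Let $N$ be a regular neighborhood of $\G_n$ in $S_n$, with reversed orientation. There is an orientation-preserving homeomorphism $\theta$ from $N$ onto $S_n$ cut along $\G_n$. It has an $H_n$-equivariant lift $\widetilde\theta$ whose boundary values are given by the retraction onto the tree.
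\end{lemma}

\begin{proof}
The inclusion of $N$ in the handlebody $(\Hs\cup\Omega(H_n))/H_n$ induces an isomorphism of fundamental groups. Hence the handlebody is $N\times[0,1]$ with $N=N\times\{0\}$ \cite[Theorem 10.2]{He}. The inclusion is therefore homotopic in the handlebody, relative to $\partial N$, to a homeomorphism onto the closure of $S_n-N$. This homeomorphism exchanges the two sides of $\partial N$, so it reverses the orientation of $S_n$. We lift the homotopy and collapse $N$ onto the graph.
\end{proof}

Next, we find room for $\G_n$ in $R$. Let $\Pi_l$ be the rectangle $[0,l]\times[0,1]$ with a disk of radius $1/4$ removed from the center of each unit square.

\begin{lemma}\label{strip}
For every $l$, there is a $\pi_1$-injective embedding $\Pi_l\to R$ which avoids any given compact set. It is locally bi-Lipschitz with a constant independent of $l$ and of the compact set.
\end{lemma}

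\begin{proof}
By the collar lemma, the injectivity radius is bounded below on the $(L+1)$-neighborhood of $R_L$. Triangulate a neighborhood of the $L$-neighborhood with small triangles that are uniformly bi-Lipschitz to a fixed one. In the subcomplex of triangles meeting the $L$-neighborhood, take a long shortest edge path $c$.

At each vertex $x$ of $c$ there are two non-commuting edge loops in this subcomplex, of length at most a constant $L'$. For $x$ away from the ends of $c$, let $F_x$ be a regular neighborhood of these loops and of the subpath of $c$ of radius $L'$ about $x$. As $c$ is shortest, it meets $F_x$ in a single proper arc. If every component of $F_x-c$ had trivial image in $\pi_1(R)$, the image of $\pi_1(F_x)$ would be cyclic. So $F_x-c$ contains an essential simple closed curve, which we join to $c$ by an arc in $F_x$.

We do this for vertices spaced $5L'$ apart. A neighborhood of the resulting graph is a strip with a row of holes. Only finitely many combinatorial configurations occur, so the strip is uniformly bi-Lipschitz to some $\Pi_l$. After the last hole is discarded, no complementary component in $R$ is a disk. Hence the strip is $\pi_1$-injective. Finally, by area, only boundedly many of its squares meet a given compact set, and we pass to a substrip.
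\end{proof}

A \emph{gate} is a copy of a fixed disk with four holes, together with a diameter which has two holes on each side. Every four consecutive squares of $\Pi_l$ contain a standard copy of the gate.

Fix a large integer $\lambda$. The graph $\G_n$ is a tree with loops attached. We can therefore draw it periodically in a long rectangle, with the cyclic orders at the vertices opposite to those in $S_n$. On each edge we place $\lambda$ small disjoint gates, each meeting the graph exactly in its diameter, and we remove their holes. Block by block, this perforated rectangle is diffeomorphic to some $\Pi_l$ by a periodic map which takes the gates to the standard ones in the standard way.

Lemma \ref{strip} now embeds $\G_n$ in $R$. The bi-Lipschitz constant of the embedding depends on $\lambda$ but not on $n$. \emph{On each gate, measured against the standard gate, it is also independent of $\lambda$.} Every complementary component of the graph contains an essential curve, so the graph is $\pi_1$-injective. We regard $b_k$ and $y_k$ also as elements of $\Gamma$.

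Take a periodic neighborhood $N$ of the embedded graph which is a fixed band about the diameter in each gate. To identify this graph with the model, divide each edge of the model into $2\lambda+1$ arcs of equal length. We let the diameters of the gates correspond affinely to the even-numbered arcs, and use a periodic bi-Lipschitz identification elsewhere. We choose the map $\theta$ of Lemma \ref{product} to be bi-Lipschitz, with these boundary values. No uniform bound on $\theta$ in the interior of $N$ is needed.

For every $m\in\mathbb N$, we make this construction with $n=m$ and call the neighborhood $N_m$. We choose the strips so that the $m$-th one is at distance at least $m$ from all the others.

For a finite set $A\subset\mathbb N$, let $\mu_A$ be the complex dilatation of $\theta$ on each $N_m$ with $m\in A$, and $0$ elsewhere. Let $\widetilde N\subset\D$ be the preimage of the union of these $N_m$. Put $f=f_{\mu_A}$, $\Omega=f(\D)$ and $\Omega^*=f(\D^*)$. Let $\varphi_A\in T(\Gamma)$ be the Schwarzian derivative of $f|_{\D^*}$, and write
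$$
e=e_\Omega\circ f\ \text{ on }\D,\qquad e^*=e_{\Omega^*}\circ f\ \text{ on }\D^* .
$$

Let $\sigma$ be the length metric on $\D$ which is hyperbolic outside $\widetilde N$, and is $\lambda$ times the pull-back of the model metric by $\widetilde\theta$ on $\widetilde N$. It is conformal for $\mu_A$. We call a point \emph{$K$-regular} if it is the center of a disk which is $K$-bi-Lipschitz, for $\sigma$, to the unit disk. By periodicity, all points are $K$-regular with $K$ depending on $\lambda$ but not on $A$.

\begin{lemma}\label{local}
Suppose that $z\in\D$ is joined to $\gamma_1z$ and $\gamma_2z$ by paths of $\sigma$-length at most $K$ consisting of $K$-regular points, where $\gamma_1,\gamma_2\in\Gamma$ do not commute. Then $\widehat\gamma_1$ and $\widehat\gamma_2$ move $e(z)$ by at most $C(K)$. Moreover, $f$ maps the $\sigma$-ball of radius $1/(2K)$ about $z$ to a set of hyperbolic diameter at most $C(K)$, which contains the hyperbolic disk of radius $1/C(K)$ about $f(z)$.
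\end{lemma}

\begin{proof}
In the given disks, $f$ is a $K^2$-quasiconformal embedding into $\Omega$. On the concentric disks of half the radius, it is uniformly quasisymmetric for the hyperbolic metric of $\Omega$, and the images have bounded diameter. This gives the upper bounds. Along the paths, the images of consecutive disks have comparable diameters. If the first image were very small, both elements would move $f(z)$ by less than the Margulis constant, and they would commute.
\end{proof}

The purpose of the gates is to make the actual group close to the model.

\begin{lemma}\label{steer}
Given $\delta>0$, the following holds if $\lambda$ is large enough. For every finite $A$, every $m\in A$ and every $k$ with $\lambda\le k\le m-\lambda$, there is a M\"obius transformation $M_k$ such that $M_k\widehat b_{k+i}M_k^{-1}$ is within $\delta$ of $b_i\in H$ for $|i|\le3$.
\end{lemma}

\begin{proof}
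Consider any sequence of such data with $\lambda\to\infty$. Set
$$
g=M\circ f\circ\widetilde\theta^{-1}\circ\tau^k,
$$
where the M\"obius transformation $M$ is chosen so that $g(\zeta)=\zeta+O(1/\zeta)$ at $\infty$. The map $g$ is univalent, and its domain eventually contains any compact subset of $\Omega(H)-\G$. It conjugates $b_i$ to $M\widehat b_{k+i}M^{-1}$. So it suffices to show that $g$ tends to the identity.

By injectivity and Koebe's theorem, the maps $g$ are uniformly bounded on bounded sets. By the area formula, so are their Dirichlet integrals. Let $g_\infty$ be a subsequential limit on $\Omega(H)-\G$.

Fix a compact arc in the interior of an edge of $\G$, with normal coordinates $(x,t)$. Write $g(x,t)$ and $g'(x,t)$ for the values of $g$ and of its complex derivative. In this proof, constants are independent of $\lambda$. Define
$$
p_\pm(x)=\bigl(g(x,\pm1/\lambda),\,|g'(x,\pm1/\lambda)|/\lambda\bigr)\in\Hs .
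$$

Suppose first that $x$ is the midpoint of an arc corresponding to a lifted gate with center $z$. From the point of $\widetilde N$ corresponding to $(x,1/\lambda)$, we can cross $\partial\widetilde N$ and go around either of the two holes on that side. Lemma \ref{local} applies to these two paths, with $K$ independent of $\lambda$. Together with (E2) and Koebe's theorem, it shows that the corresponding two elements of $MGM^{-1}$ move $p_+(x)$ a bounded distance. They also move $Me^*(z^*)$ a bounded distance, because the loops have bounded length in $R$. By Lemma \ref{two}, $p_+(x)$ is at a bounded distance from $Me^*(z^*)$. The same holds for $p_-(x)$.

The midpoints are $O(1/\lambda)$ apart. By Koebe's theorem, $d(p_+(x),p_-(x))$ is therefore bounded for all $x$. Hence
$$
|g(x,1/\lambda)-g(x,-1/\lambda)|\le C|g'(x,1/\lambda)|/\lambda .
$$
The area bound and the mean value inequality give $\int|g'(x,1/\lambda)|^2dx\le C\lambda$. We apply the Cauchy--Schwarz inequality along the normal segments and obtain
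$$
\int|g(x,t)-g(x,-t)|^2dx\le Ct
$$
for all small $t\ge1/\lambda$. In the limit, this holds for $g_\infty$ and all small $t>0$. By Morera's theorem, $g_\infty$ extends holomorphically across the arc.

The vertices of $\G$ are isolated in $\Omega(H)$, and the limit set of $H$ has zero length. Both are removable for bounded holomorphic functions. So $g_\infty$ is entire, and by the normalization it is the identity.
\end{proof}

From now on, constants $C$ may depend on $R$ and $\lambda$, but not on $A$. For $z\notin\widetilde N$, put $z^\dagger=z^*$. For $z\in\widetilde N$, let $z^\dagger$ be the reflection of a $\sigma$-nearest point of $\partial\widetilde N$, chosen in an equivariant Borel way.

\begin{lemma}\label{global}
For all $z,z'\in\D$, we have:
\begin{enumerate}
\item $d(e(z),e^*(z^\dagger))\le C$;
\item $\sigma(z,z')\le C$ if $d_\Omega(f(z),f(z'))\le1$;
\item $\rho_{\D^*}^{-2}(z^*)|\varphi_A(z^*)|\to0$ as $d(z,\widetilde N)\to\infty$, uniformly in $A$.
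\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be within $\sigma$-distance $2$ of $\widetilde N$. We can reach a gate from $z$ by a path of bounded length, going first to $\partial\widetilde N$ and then along it. Two holes of this gate give non-commuting elements which satisfy the hypothesis of Lemma \ref{local}. They also move $e^*(z^\dagger)$ a bounded distance. So (1) holds at $z$ by Lemma \ref{two}.

On $\mathcal Z=\{z: d(z,\widetilde N)\ge1\}$ we use a maximum principle. Put $w=f(z)$ and $w'=f(z^*)$, and consider the M\"obius invariant quantities
$$
\Theta=\tfrac14\rho_\Omega(w)\rho_{\Omega^*}(w')|w-w'|^2,\qquad
\Lambda=\frac{\rho_\D(z)}{\rho_\Omega(w)|f'(z)|}.
$$
Normalize so that $w=0$, $w'=\infty$, and $\Omega^*$ has the Riemann map $\zeta+a_0+a_1/\zeta+\cdots$. Then $\Omega$ has conformal radius $1/\Theta$ at $0$, and hence area at least $\pi/\Theta^2$. The area theorem and (E2) give
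\begin{equation}\label{area}
\begin{gathered}
\rho_{\D^*}^{-2}(z^*)|\varphi_A(z^*)|=\tfrac32|a_1|\le\tfrac32\sqrt{1-\Theta^{-2}},\\
d(e(z),e^*(z^*))=\log\Theta+O(1).
\end{gathered}
\end{equation}

On $\mathcal Z$, $w$ is holomorphic in $z$ and $w'$ is antiholomorphic. Hence
$$
4\partial\bar\partial\log|w-w'|^2=8\operatorname{Re}\frac{w_z\,w'_{\bar z}}{(w-w')^2}\ge-\frac{2\rho_\D^2}{\Lambda\Theta}.
$$
For the hyperbolic Laplacian $\Delta$ of $\D$, the curvature equation now gives
$$
\Delta\log\Theta\ge1+\Lambda^{-2}-\frac2{\Lambda\Theta}\ge1-\Theta^{-2},
\qquad \Delta\log\Lambda=1-\Lambda^{-2}.
$$
Thus both $h=\log\Theta$ and $h=\log\Lambda$ satisfy $\Delta h\ge1-e^{-2h}$. For each fixed $A$, both are bounded above on $\mathcal Z$, by the compactness of normalized quasiconformal maps of bounded dilatation. On $\partial\mathcal Z$ they are at most $C$, by the first paragraph, Lemma \ref{local} and Koebe's theorem.

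Fix $z\in\mathcal Z$ and $0<s<1/2$. The function $h-s\log\cosh d(z,\cdot)$ attains its maximum on $\mathcal Z$. Since $\Delta\log\cosh d\le2$, we have $1-e^{-2h}\le2s$ at an interior maximum. Therefore
$$
h(z)\le\max\bigl\{-\tfrac12\log(1-2s),\ C-s\log\cosh d(z,\partial\mathcal Z)\bigr\}.
$$
So $\Theta$ and $\Lambda$ are bounded uniformly in $A$, and $\Theta\to1$ far from $\widetilde N$. By \eqref{area}, this proves (1) and (3).

By Lemma \ref{local} and the bound for $\Lambda$, the image of every $\sigma$-ball of radius $1$ contains a hyperbolic disk of radius $1/C$ about the image of its center. This proves (2).
\end{proof}

\section{Surfaces with unbounded thick parts}\label{6}

We now prove the counterpart of Theorem \ref{positive}. No upper bound on the injectivity radius is assumed.

\begin{theorem}\label{negative}
Suppose that, for some $L$, the diameters of the components of $R_L$ are not bounded. Then $\Int S(\Gamma)$ has continuum many components whose images in $B_0(\Gamma)\backslash B(\Gamma)$ are pairwise disjoint. One of them contains $T(\Gamma)$.
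\end{theorem}

We keep the notation of Section \ref{5}. We say that $x,x'\in\D^*$ are \emph{$C$-linked} if
$$
d(e^*(x),e^*(x'))\le C\quad\text{and}\quad |j(f(x))-j(f(x'))|_{e^*(x)}\le C\|dj\|
$$
for every section $j$ on $\Omega^*$. This relation is $\Gamma$-invariant. Points at bounded distance are linked with a bounded constant. So are the ends of a bounded chain of linked points.

For $m\in A$, let $x_k\in\D^*$ be the reflection of the lift of the vertex $u_k$ in $N_m$ that corresponds to $\tau^ku$. Put $q_k=e^*(x_k)$. The distances $d(x_k,x_{k+1})$ and $d(x_k,y_kx_k)$ are bounded.

\begin{lemma}\label{link}
If $\lambda$ is large enough, then $x_k$ and $b_kx_k$ are $C$-linked for $0\le k\le m$, with $C$ independent of $A$, $m$ and $k$.
\end{lemma}

\begin{proof}
For $\lambda\le k\le m-\lambda$, put $p_k=M_k^{-1}(o)$, where $M_k$ is given by Lemma \ref{steer}. Suppose that $k+3$ also lies in this range. The elements $\widehat b_{k+1}$ and $\widehat b_{k+2}$ move $p_k$ and $p_{k+3}$ by amounts bounded in terms of $H$ alone. By Lemma \ref{two}, so is $d(p_k,p_{k+3})$. Write $\widehat P_k=1-(\widehat b_k^{-1})_*$. By Lemmas \ref{nil} and \ref{steer}, we can fix $\lambda$ so large that
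\begin{equation}\label{contract}
|\widehat P_{k+3}\widehat P_{k+2}\widehat P_{k+1}X|_{p_{k+3}}\le\tfrac12|X|_{p_k}\qquad(X\in\g).
\end{equation}

By \eqref{words}, $\widehat y_k$ and $\widehat y_{k+1}$ move $p_k$ a bounded distance, and they do the same to $q_k$. Hence $d(p_k,q_k)\le C$, and $d(q_k,\widehat b_kq_k)\le C$ in this range. Every other $b_k$ is reached from $b_0=y_0$ or from $b_{m-\lambda}$ by at most $2\lambda$ steps of the recursion $b_{k+1}=b_k^{-1}y_{k+1}b_k$. So the last bound holds for all $k$.

Let $j$ be a section with $\|dj\|\le1$. Put $J_k=j(f(x_k))$ and $\chi_k(\gamma)=\widehat\gamma\cdot J_k-J_k$, and set $\xi_k=\chi_k(b_k^{-1})$. The cocycle identity applied to $b_{k+1}^{-1}=b_k^{-1}y_{k+1}^{-1}b_k$ gives
$$
\chi_k(b_{k+1}^{-1})=\widehat P_{k+1}\xi_k+(\widehat b_k^{-1})_*\chi_k(y_{k+1}^{-1}).
$$
Also $\xi_{k+1}=\chi_k(b_{k+1}^{-1})-\widehat P_{k+1}(J_{k+1}-J_k)$. The vectors $\chi_k(y_{k+1}^{-1})$ and $J_{k+1}-J_k$ are bounded at $q_k$. Therefore
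$$
|\xi_{k+1}-\widehat P_{k+1}\xi_k|_{q_k}\le C,\qquad |\xi_0|_{q_0}\le C .
$$
Each $\widehat P_k$ is bounded at $q_k$. In the middle range, \eqref{contract} gives
$$
|\xi_{k+3}|_{p_{k+3}}\le\tfrac12|\xi_k|_{p_k}+C .
$$
Only boundedly many steps lie outside this range. Hence $|\xi_k|_{q_k}\le C$ for all $k$.
\end{proof}

We fix such a $\lambda$.

\begin{proposition}\label{ball}
There is $r>0$ such that, for every finite $A$, the ball of radius $r$ about $\varphi_A$ lies in $T(\Gamma)$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{radius} to the map $f(z)\mapsto f(z^\dagger)$. By Lemma \ref{global} (1) and (2), it suffices to show that $z^\dagger$ and $z'^\dagger$ are linked with a bounded constant whenever $\sigma(z,z')$ is bounded. Using the bi-Lipschitz charts along $\partial\widetilde N$, we can join $z$ to $z'$ by boundedly many bounded arcs, each lying in $\widetilde N$ or in the closure of its complement. Arcs of the second kind have bounded hyperbolic length. It remains to consider two boundary points of a component of $\widetilde N$ whose images under $\widetilde\theta$ are at a bounded distance in $\Omega(H_m)$.

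The reflection of such a boundary point is at a bounded distance from some $\gamma x_k$ with $\gamma\in H_m$. Its image under $\widetilde\theta$ is at a bounded distance from the corresponding cell $\gamma\tau^kQ$. The cells of our two points are thus joined by a bounded chain of adjacent cells. The cells adjacent to $\gamma\tau^kQ$ correspond to $\gamma x_{k\pm1}$ and $\gamma b_k^{\pm1}x_k$. By Lemma \ref{link}, these points are linked to $\gamma x_k$.
\end{proof}

Nevertheless, the Epstein maps of $\varphi_A$ are far from being uniformly quasi-isometric.

\begin{lemma}\label{distort}
For $m\in A$ and $0\le k\le m$, we have
$$
d(e^*(x_0),e^*(b_kx_0))\le C(k+1),\qquad 2^k/C-1\le d(x_0,b_kx_0)\le C_k,
$$
where $C_k$ does not depend on $m$ or $A$.
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{link} and $d(q_0,q_k)\le Ck$. The recursion expresses $b_k$ as a reduced word in $y_0,\dots,y_k$ which does not depend on $m$. This gives the last inequality. The word contains $2^k$ letters $y_0^{\pm1}$.

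In a gate on the loop at $v_0$, take a simple closed curve $c$ of bounded length which crosses the diameter twice and encloses one hole on each side. Every component of $R-(\G_m\cup c)$ contains an essential curve, so its lifts are unbounded. Consequently, a lift of $c$ meets a lift of $\G_m$ at most once.

The path in the tree from $x_0$ to $b_kx_0$ therefore crosses $2^{k+1}$ distinct lifts of $c$, each of which separates these two points. The injectivity radius is bounded below along $c$, so a unit disk meets only boundedly many of its lifts. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
For an arbitrary $A\subset\mathbb N$, let $\varphi_A$ be a locally uniform subsequential limit of $\varphi_{A\cap[1,n]}$. By Proposition \ref{ball}, the forms $\varphi_{A\cap[1,n]}+\psi$ lie in $S(\Gamma)$ for all $\psi\in B(\Gamma)$ with $\|\psi\|<r$. So does their limit $\varphi_A+\psi$. Hence $\varphi_A$ lies in a component $U_A$ of $\Int S(\Gamma)$. The estimates of Lemmas \ref{global} (3) and \ref{distort} pass to the limit.

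Let $\phi_m$ be a M\"obius automorphism of $\D^*$ sending $\infty$ to the point $x_0$ of the $m$-th chain. For an infinite set $I\subset\mathbb N$, we call $\varphi\in S(\Gamma)$ \emph{$I$-regular} if all locally uniform limit points of $(\phi_m^*\varphi)_{m\in I}$ lie in $T(1)$.

The chains tend to infinity in $R$. So two elements of $S(\Gamma)$ which differ by an element of $B_0(\Gamma)$ have the same limit points. Next, let $\varphi$ and $\varphi'$ lie in one component of $\Int S(\Gamma)$. Applying Theorem \ref{EKK} along a finite chain of complex disks, we see that $f_{\varphi'}\circ f_\varphi^{-1}$ extends to a quasiconformal map of $\Chat$. By compactness, the corresponding limit domains are also quasiconformally equivalent in $\Chat$. Thus $I$-regularity is constant on each component, and is unchanged by adding elements of $B_0(\Gamma)$.

Suppose now that $I=A-A'$ is infinite. By Lemma \ref{global} (3), $\phi_m^*\varphi_{A'}\to0$ along $I$, so $\varphi_{A'}$ is $I$-regular. On the other hand, take a limit point of $\phi_m^*\varphi_A$ along $I$. By Lemma \ref{distort}, for every $k$ its Epstein map sends two points at distance at least $2^k/C-1$ to points at distance at most $C(k+1)$. By (E3), $\varphi_A$ is not $I$-regular.

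Hence $U_A$ and $U_{A'}$ have disjoint images in $B_0(\Gamma)\backslash B(\Gamma)$. We finish by taking continuum many sets, including the empty set, with pairwise infinite symmetric differences. The component $U_\emptyset$ contains $T(\Gamma)$.
\end{proof}

\section{The criterion and its applications}\label{7}

The image of the quotient Bers embedding of $R$ is the projection of $T(\Gamma)$ to $B_0(\Gamma)\backslash B(\Gamma)$; see \cite{EMS}, \cite{Mat3}. Combining the previous sections, we obtain the main result.

\begin{theorem}\label{criterion}
Let $R=\D/\Gamma$ be a Riemann surface whose injectivity radius is bounded above. The following conditions are equivalent:
\begin{enumerate}
\item $\Int S(\Gamma)=T(\Gamma)$;
\item $\Int S(\Gamma)$ has fewer than continuum many components;
\item the image of the quotient Bers embedding is the whole projection of $\Int S(\Gamma)$;
\item for every $\eta\in(0,1]$, the $\eta$-pieces of $R$ have uniformly bounded area.
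\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{positive}, (4) implies (1), and (1) clearly implies (2) and (3).

Suppose that (4) fails for some $\eta$. From each $\eta$-piece remove the standard cusp neighborhoods and the standard collars of its boundary geodesics, slightly shrunk. What remains is connected and has at least a fixed proportion of the area. Its injectivity radius is bounded below in terms of $\eta$. The diameters of these sets are not bounded, since their areas are not.

These sets lie in $R_L$ for some $L$. Otherwise, a geometric limit based in them would be a trivial or cyclic discrete group whose quotient has injectivity radius bounded above, and no such group exists. By Theorem \ref{negative}, conditions (1), (2) and (3) all fail.
\end{proof}

If the injectivity radius is also bounded below, then $R$ is a single $\eta$-piece for small $\eta$. In this case \eqref{star} holds if and only if $R$ is compact.

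The next consequence shows that the theorems of Gehring and Shiga cover all regular covers of finite area surfaces for which \eqref{star} is true.

\begin{corollary}
Let $\Gamma$ be a normal subgroup of a torsion-free cofinite Fuchsian group $\Gamma_0$. Then $\Int S(\Gamma)=T(\Gamma)$ if and only if $\Gamma$ is trivial or has finite index in $\Gamma_0$.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{GS}. Suppose that $\Gamma$ is nontrivial and of infinite index. Being normal, it contains two non-commuting elements. Take a compact connected subset of $\D/\Gamma_0$ which carries the fundamental group. Its preimage in $R$ is connected and unbounded, and by normality it lies in some $R_L$. Theorem \ref{negative} applies.
\end{proof}

For example, \eqref{star} fails for $\mathbb C-\mathbb Z$ and for every infinite abelian cover of a closed hyperbolic surface.

Flute surfaces show how both alternatives occur for a fixed topological type. Glue pairs of pants in a row along geodesics of lengths $\ell_n\le1$, with arbitrary twists, and let all other boundary components be cusps. By the collar lemma, the only sufficiently short closed geodesics are the gluing curves. Hence \eqref{star} holds if and only if, for every $\eta$, the runs of consecutive indices with $\ell_n\ge\eta$ have bounded length. It holds for $\ell_n=1/(1+\operatorname{ord}_2n)$, although half of the lengths equal $1$. It fails if $\ell_{k^2}=1/k$ and all other lengths equal $1$.

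When the injectivity radius is unbounded, Theorem \ref{negative} still shows that \eqref{star} forces the components of each $R_L$ to have bounded diameter. We do not know whether this condition is sufficient in that generality.

\begin{thebibliography}{99}

\bibitem{Be} L. Bers, On boundaries of Teichm\"uller spaces and on Kleinian groups I, Ann. of Math. 91 (1970), 570--600.

\bibitem{Ch} V. Chuckrow, On Schottky groups with applications to Kleinian groups, Ann. of Math. 88 (1968), 47--61.

\bibitem{DE} A. Douady and C. J. Earle, Conformally natural extension of homeomorphisms of the circle, Acta Math. 157 (1986), 23--48.

\bibitem{EKK} C. J. Earle, I. Kra and S. L. Krushkal', Holomorphic motions and Teichm\"uller spaces, Trans. Amer. Math. Soc. 343 (1994), 927--948.

\bibitem{EMS} C. J. Earle, V. Markovic and D. Saric, Barycentric extension and the Bers embedding for asymptotic Teichm\"uller space, Contemp. Math. 311 (2002), 87--105.

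\bibitem{Ep} C. L. Epstein, The hyperbolic Gauss map and quasiconformal reflections, J. Reine Angew. Math. 372 (1986), 96--135.

\bibitem{Fl} W. J. Floyd, Group completions and limit sets of Kleinian groups, Invent. Math. 57 (1980), 205--218.

\bibitem{Ge} F. W. Gehring, Univalent functions and the Schwarzian derivative, Comment. Math. Helv. 52 (1977), 561--572.

\bibitem{He} J. Hempel, 3-Manifolds, Ann. of Math. Studies 86, Princeton Univ. Press, 1976.

\bibitem{Jo} T. J{\o}rgensen, On discrete groups of M\"obius transformations, Amer. J. Math. 98 (1976), 739--749.

\bibitem{Leh} O. Lehto, Univalent Functions and Teichm\"uller Spaces, Springer, 1987.

\bibitem{Md} R. Matsuda, New degeneration phenomenon for infinite-type Riemann surfaces, arXiv:2405.04178.

\bibitem{Mat1} K. Matsuzaki, Simply connected invariant domains of Kleinian groups not in the closures of Teichm\"uller spaces, Complex Variables 22 (1993), 93--100.

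\bibitem{Mat2} K. Matsuzaki, The interior of discrete projective structures in the Bers fiber, Ann. Acad. Sci. Fenn. Math. 32 (2007), 3--12.

\bibitem{Mat3} K. Matsuzaki, Injectivity of the quotient Bers embedding of Teichm\"uller spaces, Ann. Acad. Sci. Fenn. Math. 44 (2019), 657--679.

\bibitem{MT} K. Matsuzaki and M. Taniguchi, Hyperbolic Manifolds and Kleinian Groups, Oxford Univ. Press, 1998.

\bibitem{Sh} H. Shiga, Characterization of quasi-disks and Teichm\"uller spaces, T\^ohoku Math. J. 37 (1985), 541--552.

\bibitem{Su} T. Sugawa, On the space of schlicht projective structures on compact Riemann surfaces with boundary, J. Math. Kyoto Univ. 35 (1995), 697--732.

\bibitem{Sul} D. Sullivan, Quasiconformal homeomorphisms and dynamics II: Structural stability implies hyperbolicity for Kleinian groups, Acta Math. 155 (1985), 243--260.

\bibitem{Tu} P. Tukia, On isomorphisms of geometrically finite M\"obius groups, Publ. Math. IH\'ES 61 (1985), 171--214.

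\bibitem{Zh} I. V. Zhuravlev, Univalent functions and Teichm\"uller spaces, Soviet Math. Dokl. 21 (1980), 252--255.

\end{thebibliography}

\end{document}
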